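\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Percival's conjecture for mushroom billiards and generic mixed systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Percival conjectured that the eigenfunctions of a mixed Hamiltonian system divide into a regular and a chaotic family, with densities given by the volumes of the corresponding regions of phase space. Gomes proved a weak form of this, with upper densities, for almost every Bunimovich mushroom. We prove the full conjecture for all stalk lengths outside a set of Hausdorff dimension zero. For these lengths, no sequence of eigenfunctions at all has mass in both regions, and the separation holds with exponentially small error.

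On a closed manifold whose integrable region consists of Diophantine tori, the same method proves the conjecture after a generic lower order perturbation. It also shows that, for almost every metric on an orientable surface, every torus in a KAM family carries, together with its time reversal, the entire mass of a sequence of eigenfunctions.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact connected Riemannian manifold of dimension at least two, possibly with piecewise smooth boundary. Let $(u_j)$ be an orthonormal basis of Dirichlet eigenfunctions, with eigenvalues $E_1\le E_2\le\dots$. A measure $\mu$ on $S^*M$ is a \emph{semiclassical measure} of a sequence of eigenfunctions if, along a subsequence,
\[
\mu_j(a):=\langle a(x,E_j^{-1/2}D)u_j,u_j\rangle\longrightarrow\int a\,d\mu
\]
for all symbols $a$ compactly supported over the interior of $M$. We write $\mu_L$ for the Liouville probability measure, and $\mu_U=\mu_L|_U/\mu_L(U)$. The following conjecture goes back to \cite{Pe}. We use the formulation of \cite[Chapter 3]{G1}.

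\begin{con}[Percival's Conjecture]\label{con}
Suppose that $S^*M$ is, up to a null set, the disjoint union of an invariant set $U$ of positive measure on which the flow is ergodic, and an invariant set $\I$ on which it is completely integrable. Then there are disjoint sets $A,B\subset\N$ such that
\begin{enumerate}
\item $A$ and $B$ have natural densities $\mu_L(U)$ and $\mu_L(\I)$;
\item the only semiclassical measure of $(u_j)_{j\in A}$ is $\mu_U$;
\item every semiclassical measure of $(u_j)_{j\in B}$ is supported in $\overline\I$.
\end{enumerate}
\end{con}

\subsection*{Mushroom billiards}
Fix $0<r_1<r_2$. Let $S$ be the closed upper semidisk of radius $r_2$ about the origin, and let $R_t=[-r_1,r_1]\times[-t,0]$. The mushroom $M_t$ is the interior of $S\cup R_t$. We call $R_t$ the \emph{stalk} and $S\cap R_t$ the \emph{mouth}. The sets
\[
\I=\{(z,\xi)\in S^*M_t: z\in S,\ |z\wedge\xi|>r_1\},\qquad U_t=S^*M_t\setminus\overline\I
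\]
are open, and their union has full measure. The flow on $\I$ is that of the semidisk, and Bunimovich \cite{Bu} proved that the flow on $U_t$ is ergodic.

Barnett and Betcke \cite{BB} tested Conjecture \ref{con} numerically on this example. Galkowski \cite{Ga} proved that, along a density one subsequence, semiclassical measures restrict to multiples of $\mu_L$ on $U_t$. The strongest result known to us is that of Gomes \cite{G1,G2}: for almost every $t\in(0,2]$, the conjecture holds with \emph{upper} densities in place of natural densities.\footnote{The arXiv preprint of \cite{G2} states the conclusion with natural densities. The thesis and the journal version claim only upper densities.} This describes the eigenfunctions only along an unspecified sequence of energy scales. Our main result is the following.

\begin{thm}[Main Theorem]\label{main}
There is a set $\mathcal N\subset(0,\infty)$ of Hausdorff dimension zero such that, for every $t\notin\mathcal N$,
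\begin{enumerate}
\item[(i)] Conjecture \ref{con} holds for every orthonormal eigenbasis of $M_t$;
\item[(ii)] every semiclassical measure $\mu$ of $M_t$ satisfies $\mu(U_t)=0$ or $\mu(\I)=0$.
\end{enumerate}
\end{thm}

No density zero subsequence is discarded in (ii). It is a consequence of an estimate for individual eigenfunctions. Let $u$ have eigenvalue $\lambda^2$, and write $u=\sum_{n\ge1}f_n(r)\sin n\theta$ in the semi-annulus $S\cap\{r>r_1\}$. The part of $u$ that lives well inside $\I$ is
\[
\Pi_\epsilon u=1_{\{r>r_1+\epsilon\}}\sum_{n\ge(r_1+\epsilon)\lambda}f_n(r)\sin n\theta .
\]
Let $\phi_{n,k}=J_n(\lambda_{n,k}r)\sin n\theta$ be the Dirichlet eigenfunctions of $S$, extended by zero to $M_t$.

\begin{thm}\label{quant}
Let $t\notin\mathcal N$ and $0<\epsilon<r_2-r_1$. There is $c>0$ such that every normalised eigenfunction $u$ of $M_t$ with $\lambda$ sufficiently large satisfies one of the following.
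\begin{enumerate}
\item[(a)] $\|\Pi_\epsilon u\|\le e^{-c\lambda}$.
\item[(b)] The $L^2$ norm of $u$ on $R_t\cup(S\cap\{r<r_1\})$ is at most $e^{-c\lambda}$, and $u$ is within $e^{-c\lambda}$ in $L^2(M_t)$ of the span of those $\phi_{n,k}$ with $n\ge r_1\lambda$ and $|\lambda_{n,k}-\lambda|\le e^{-c\lambda}$.
\end{enumerate}
\end{thm}

\subsection*{Mixed and KAM systems on closed manifolds}
A \emph{KAM family} is a compact, Whitney smooth family of invariant Lagrangian tori with uniformly Diophantine frequencies (Definition \ref{kamdef}). A \emph{KAM set} is a finite disjoint union of such families. We write $\nu_\Lambda$ for the invariant probability measure on a torus $\Lambda$, and $-\Lambda$ for its image under $\xi\mapsto-\xi$.

\begin{thm}\label{mixed}
Let $M$ be closed and satisfy the hypotheses of Conjecture \ref{con}, and suppose that $\I$ is, up to a null set, a countable disjoint union of KAM families. Let $V$ be a smooth real potential such that
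\begin{equation}\label{speeds}
\int V\,d\nu_\Lambda\ne\int V\,d\mu_U\quad\text{for almost every torus }\Lambda\subset\I.
\end{equation}
Then the conclusion of Conjecture \ref{con} holds for $-\Delta+tV$ for all $t\in\R$ outside a set of Hausdorff dimension zero. The same is true if $V$ is a self-adjoint classical pseudodifferential operator of order zero whose principal symbol satisfies \eqref{speeds}.
\end{thm}

The hypothesis on $\I$ holds whenever $\I$ has local action-angle variables and almost every frequency vector is Diophantine. Condition \eqref{speeds} holds for almost every potential unless $M$ is covered by a torus, and for almost every operator of order zero in all cases (Remark \ref{generic}).

For KAM systems, Gomes \cite{G1,G3} showed that generic one-parameter families fail to be quantum ergodic at almost every parameter. On surfaces, Gomes and Hassell \cite{GH} found semiclassical measures with \emph{positive} mass on almost every KAM torus; see \cite{YL} for work in higher dimensions. It is suggested in \cite[Section 6.1]{G1} that the \emph{entire} mass might lie on one torus. We prove this for generic perturbations of two kinds.

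Give $[-1,1]^\N$ the product of the uniform measures. Let $\gamma_k$ be smooth quadratic forms on $T^*M$ whose span is dense in the continuous ones, with $\sum\|\gamma_k\|_{C^0}<1$ and $\sum\|\gamma_k\|_{C^l}<\infty$ for all $l$. Let $Q_k$ be self-adjoint classical pseudodifferential operators of order zero, summable in every seminorm, whose principal symbols span a dense subspace of $C(S^*M)$.

\begin{thm}\label{kam}
Let $(M,g)$ be closed. The following hold for almost every $\omega\in[-1,1]^\N$.
\begin{enumerate}
\item[(i)] Define a metric by $g_\omega^{-1}=g^{-1}+\sum\omega_k\gamma_k$, and let $\K=-\K$ be any KAM set for $g_\omega$. Assume that $M$ is an orientable surface, or that the tori in $\K$ are graphs over $M$. Then every real orthonormal eigenbasis of $\Delta_{g_\omega}$ has a subsequence of natural density $\mu_L(\K)$ whose semiclassical measures are precisely the measures $\frac12(\nu_\Lambda+\nu_{-\Lambda})$, $\Lambda\subset\K$.
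\item[(ii)] Let $\K$ be any KAM set for $g$. Then every orthonormal eigenbasis of $-\Delta_g+\sum\omega_kQ_k$ has a subsequence of natural density $\mu_L(\K)$ whose semiclassical measures are precisely the measures $\nu_\Lambda$, $\Lambda\subset\K$.
\end{enumerate}
\end{thm}

\begin{remark}
We do not prove Conjecture \ref{con} for \emph{every} stalk length, nor for any explicit one. It is not known whether $\mathcal N$ can be taken to be empty. Theorem \ref{mixed} needs a perturbation, although not one that changes the classical flow. Theorem \ref{kam} uses infinitely many parameters, so it does not formally contain the one-parameter results of \cite{G3,GH}.
\end{remark}

\subsection*{Strategy}
The idea of controlling eigenfunctions through the motion of eigenvalues in a parameter is due to Hassell \cite{Ha}, and is the basis of \cite{G1,G2,G3,GH}. Li and Zworski \cite{LZ} recently used it in shrinking windows, to select bouncing ball modes with small eigenvalue derivative in stretched stadia. We work in windows narrower than a large negative power of the energy. The bad sets of parameters are then summably small, and we can control every eigenfunction in every window.

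In Section \ref{flow} we show that, outside a set of parameters of dimension zero, two accurate quasimodes at the same energy move at the same speed. The fact that a perturbation splits a cluster on which it is not scalar is familiar from \cite{Uh,DE}. We quantify it using the concavity of sums of eigenvalues, and so need neither monotonicity nor quasimodes that depend regularly on the parameter.

In Section \ref{quasi} we observe that the integrable part of a mushroom eigenfunction is itself a quasimode, and that it has speed zero. Either this part is exponentially small, or the eigenfunction is almost stationary. In Section \ref{corner} we show that an almost stationary eigenfunction is a whispering gallery mode. The difficulty here is diffraction at the re-entrant corners. Section \ref{results} completes the proof of Theorem \ref{main}, and Section \ref{closed} treats closed manifolds.

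\section{Results on eigenvalue flow}\label{flow}

Let $\mathcal T$ be a compact interval. Let $q_t$, $t\in\mathcal T$, be positive closed quadratic forms with a common domain in a Hilbert space. We assume that the associated operators $H_t$ have discrete spectrum $E_1(t)\le E_2(t)\le\dots$, that $t\mapsto q_t(w)$ is $C^2$ for each $w$, and that
\begin{equation}\label{hyp}
|\dot q_t(w)|+|\ddot q_t(w)|\le C_0\,q_t(w),\qquad C_0^{-1}j^a\le E_j(t)\le C_0j^a
\end{equation}
for some $a,C_0>0$. We think of $\dot q_t(w)$ as the speed of $w$.

For $k\in\N$ and $\delta,\epsilon\in(0,1]$, let $X(k,\delta,\epsilon)$ be the set of $t$ with the following properties: $E_{k-1}(t)<E_k(t)$, where $E_0=0$, and the spectral subspace of $H_t$ for $[E_k(t),E_k(t)+\delta]$ contains unit vectors $w_\pm$ with $\dot q_t(w_+)-\dot q_t(w_-)\ge\epsilon$.

\begin{prop}\label{cover}
The set $X(k,\delta,\epsilon)$ is covered by $Ck^{a+1}/\epsilon$ intervals of length $16\delta/\epsilon$.
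\end{prop}

\begin{proof}
For an orthonormal $k$-tuple $e$ in the form domain, put $G_e(t)=\sum_iq_t(e_i)$. By Ky Fan's principle,
\[
F(t):=E_1(t)+\dots+E_k(t)=\min_eG_e(t).
\]
By \eqref{hyp} the forms $q_t$ are uniformly comparable. Hence any tuple with $G_e\le F+1$ at some point of $\mathcal T$ satisfies $|G_e'|+|G_e''|\le L:=Ck^{a+1}$ on all of $\mathcal T$. Since $F$ is the infimum over such tuples, $\Phi(t)=F(t)-Lt^2/2$ is concave and $CL$-Lipschitz.

Let $t\in X(k,\delta,\epsilon)$ and $s=4\delta/\epsilon$, and suppose that $[t-s,t+s]\subset\mathcal T$. Adjoin $w_\pm$ to the first $k-1$ eigenvectors of $H_t$. The resulting functions $G_\pm$ satisfy $G_\pm(t)\le F(t)+\delta$ and $G_+'(t)-G_-'(t)\ge\epsilon$. By Taylor's theorem,
\[
F(t+s)+F(t-s)\le G_-(t+s)+G_+(t-s)\le2F(t)+2\delta-\epsilon s+Ls^2 .
\]
Therefore $\Phi(t+s)+\Phi(t-s)-2\Phi(t)\le-\epsilon s/2$, and the slope of $\Phi$ drops by at least $\epsilon/2$ across $[t-s,t+s]$.

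The total drop is at most $CL$, so a maximal disjoint collection of these intervals has at most $CL/\epsilon$ members. Their doubles, together with an interval at each end of $\mathcal T$, cover $X(k,\delta,\epsilon)$.
\end{proof}

\begin{thm}\label{speed}
There is a set $\mathcal N\subset\mathcal T$ of Hausdorff dimension zero with the following property. For each $t\notin\mathcal N$ there are $\sigma,N,E_*>0$ such that, if $E\ge E_*$, $0<\delta\le E^{-N}$, and $v_1,v_2$ are unit vectors with $\|(H_t-E)v_i\|\le\delta$, then
\[
|\dot q_t(v_1)-\dot q_t(v_2)|\le\delta^\sigma .
\]
\end{thm}

\begin{proof}
For integers $p\ge2$ and $l\ge1$, let $Y_{p,l}$ be the union of the sets $X(k,2^{-l},2^{-l/p})$ over all $k$ with $k^{a+2}\le2^{l/p}$. By Proposition \ref{cover}, it is covered by $C2^{2l/p}$ intervals of length $16\cdot2^{-l(1-1/p)}$. Hence $\limsup_lY_{p,l}$ has Hausdorff dimension at most $2/(p-1)$, and
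\[
\mathcal N=\bigcap_p\limsup_{l\to\infty}Y_{p,l}
\]
has dimension zero.

Let $t\notin\mathcal N$, and fix $p$ such that $t\notin Y_{p,l}$ for all large $l$. Given $E,\delta,v_1,v_2$, choose $l$ with $2\sqrt\delta\le2^{-l}<4\sqrt\delta$. Let $P$ be the spectral projector for $[E-\sqrt\delta,E+\sqrt\delta]$. The remainders $r_i=v_i-Pv_i$ satisfy
\[
\|r_i\|\le\sqrt\delta,\qquad q_t(r_i)=\langle(H_t-E)v_i,r_i\rangle+E\|r_i\|^2\le2E\delta .
\]
By \eqref{hyp}, the unit vectors $w_i=Pv_i/\|Pv_i\|$ therefore satisfy $|\dot q_t(w_i)-\dot q_t(v_i)|\le CE\sqrt\delta$.

Let $k$ be the first index with $E_k(t)$ in the window. Then $k\le CE^{1/a}$, so $k^{a+2}\le2^{l/p}$ if $N$ and $E_*$ are large. Since $t\notin Y_{p,l}$, we have $|\dot q_t(w_1)-\dot q_t(w_2)|\le2^{-l/p}$. Thus
\[
|\dot q_t(v_1)-\dot q_t(v_2)|\le C\delta^{1/2p}+CE\sqrt\delta\le\delta^{1/3p},
\]
after increasing $N$ and $E_*$.
\end{proof}

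\section{Quasimodes}\label{quasi}

To apply Theorem \ref{speed} to mushrooms, we transport them to a fixed domain, as in \cite{Ha,G1}. Fix $t_0>0$ and a smooth function $\beta(y)$, equal to $0$ for $y\ge-t_0/3$ and to $1$ for $y\le-2t_0/3$. For $t$ in a small interval $\mathcal T$ about $t_0$, the map
\[
\Psi_t(x,y)=(x,y-(t-t_0)\beta(y))
\]
is a diffeomorphism from $M_{t_0}$ to $M_t$. We identify $L^2(M_t)$ with $L^2(M_{t_0})$ by the unitary map $f\mapsto(\det D\Psi_t)^{1/2}f\circ\Psi_t$. The Dirichlet forms become forms $q_t$ on $H_0^1(M_{t_0})$ with coefficients smooth in $t$, and \eqref{hyp} holds with $a=1$.

We cover $(0,\infty)$ by countably many such intervals and let $\mathcal N$ be the union of the exceptional sets. It has Hausdorff dimension zero.

\begin{prop}\label{hadamard}
If $v$ is supported in $S$, then $\dot q_t(v)=0$. If $u$ is any eigenfunction of $M_t$, then
\[
\dot q_t(u)=-\|\partial_yu(\cdot,-t)\|^2_{L^2(-r_1,r_1)} .
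\]
\end{prop}

\begin{proof}
The first claim holds because $\Psi_t$ is the identity on $S$. The second is Hadamard's formula. To check it, put $b=\beta\circ\Psi_t^{-1}$ and $J=1-(s-t)b'(y)$. Then
\[
q_s(u)=\int_{M_t}\big(|\partial_x(J^{-1/2}u)|^2+J^{-2}|\partial_y(J^{-1/2}u)|^2\big)J\,dx\,dy .
\]
We differentiate at $s=t$ and use $\int\nabla u\cdot\nabla(b'\bar u)=\lambda^2\int b'|u|^2$ to obtain
\[
\dot q_t(u)=\int_{-t}^0b'(y)e(y)\,dy,\qquad e(y)=\int_{-r_1}^{r_1}\big(|u_y|^2-|u_x|^2+\lambda^2|u|^2\big)\,dx .
\]
Separation of variables in the stalk shows that $e$ is constant. Since $\int b'=-1$, the claim follows by evaluating $e$ at $y=-t$.
\end{proof}

\begin{prop}\label{dichotomy}
Let $t\notin\mathcal N$ and $0<\epsilon<r_2-r_1$. There is $c_0>0$ such that every normalised eigenfunction with $\lambda$ large satisfies either $\|\Pi_\epsilon u\|\le e^{-c_0\lambda}$ or
\begin{equation}\label{slow}
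\|\partial_yu(\cdot,-t)\|\le e^{-c_0\lambda}.
\end{equation}
\end{prop}

\begin{proof}
Choose a smooth function $\chi(r)$, equal to $0$ for $r\le r_1+\epsilon/4$ and to $1$ for $r\ge r_1+\epsilon/2$. Put
\[
v=\chi(r)\sum_{n\ge(r_1+\epsilon)\lambda}f_n(r)\sin n\theta .
\]
This function is supported in $S$ and lies in the domain of the Dirichlet Laplacian on $M_t$. Each coefficient solves
\begin{equation}\label{bessel}
r(rf_n')'+(\lambda^2r^2-n^2)f_n=0 .
\end{equation}
For the $n$ that occur in $v$, we have $n^2/r^2-\lambda^2\ge c\lambda^2$ on $(r_1,r_1+3\epsilon/4)$. Agmon's estimate gives
\[
\|f_n\|_{H^1(\operatorname{supp}\chi')}\le Ce^{-c\lambda}\|f_n\|_{L^2(r_1,r_2)}
\]
uniformly in $n$. The commutator $[\Delta,\chi]$ involves only radial derivatives, so $\|(\Delta+\lambda^2)v\|\le e^{-2c_1\lambda}$ for some $c_1>0$ and all large $\lambda$.

Suppose that $\|\Pi_\epsilon u\|>e^{-c_1\lambda}$. Then $\|v\|>e^{-c_1\lambda}$, and Theorem \ref{speed} applies to $u$ and $v/\|v\|$ with $E=\lambda^2$ and $\delta=e^{-c_1\lambda}$. By Proposition \ref{hadamard}, it gives $\|\partial_yu(\cdot,-t)\|^2\le e^{-\sigma c_1\lambda}$.
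\end{proof}

\section{Almost stationary eigenfunctions}\label{corner}

In this section $t>0$ is arbitrary, and $u$ is a normalised eigenfunction satisfying \eqref{slow}. We call a quantity \emph{negligible} if it is $O(e^{-c\lambda})$, with constants depending only on $M_t$ and $c_0$. Our aim is to prove alternative (b) of Theorem \ref{quant}.

We use three elementary facts. First, comparison with the free heat kernel gives $\|u\|_\infty\le C\lambda$. Second, $u(x,y)\cosh(\lambda s)$ is a harmonic function of $(x,y,s)$. Third, a solution $f$ of \eqref{bessel}, for any real order $n$, satisfies
\begin{equation}\label{energy}
\frac{d}{dr}\Big(r^2|f'|^2+(\lambda^2r^2-n^2)|f|^2\Big)=2\lambda^2r|f|^2 .
\end{equation}

Separation of variables shows easily that $u$ is $O(e^{-c\rho\lambda})$ at depth $\rho$ in the stalk. This is not enough to pass around the corners, where we shall lose a factor $e^{C\rho\lambda}$. The next proposition improves the power of $\rho$.

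\begin{prop}\label{stalk}
There are $\gamma<1$ and $c_1>0$ such that, for all small $\rho>0$,
\[
|u(x,y)|\le C_\rho\exp(-c_1\rho^\gamma\lambda)\qquad\text{for }y\le-2\rho .
\]
\end{prop}

\begin{proof}
Translate so that the mouth is $[0,\ell]\times\{0\}$, where $\ell=2r_1$. In the stalk,
\[
u=\sum_{m\ge1}a_m(y)\sin k_mx,\qquad k_m=\frac{m\pi}{\ell},\qquad a_m''=(k_m^2-\lambda^2)a_m,\qquad a_m(-t)=0 .
\]
Fix $\eta\in(0,1)$ with $t\sqrt{(1+3\eta)^2-1}\le c_0/2$. Call $m$ \emph{low} if $k_m\le(1+3\eta)\lambda$, and \emph{high} otherwise. Solving the equation for $a_m$ and using \eqref{slow}, we find
\begin{equation}\label{modes}
|a_m(y)|\le Ce^{-c_0\lambda/2}\quad(m\text{ low}),\qquad|a_m(y)|\le|a_m(0)|\,e^{-(k_m-\lambda)|y|}\quad(m\text{ high}).
\end{equation}
It remains to bound the high coefficients $a_m(0)$. Set
\[
g(x)=\sum_mk_m^{-1}a_m(0)\cos k_mx .
\]
Then $g'=-u(\cdot,0)$ on $(0,\ell)$, and $\sum k_m^{-1}|a_m(0)|\le C\lambda$ by Cauchy--Schwarz.

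We first continue $g$ analytically. Suppose that the disk of radius $d$ about $(x,0)$ lies in $M_t$. Then $u\cosh(\lambda s)$ is bounded by $C\lambda e^{\lambda d}$ on the ball of radius $d$ about $(x,0,0)$. The degree $k$ term in its expansion in homogeneous harmonic polynomials is bounded on that ball by $(2k+1)C\lambda e^{\lambda d}$. Hence $u(\cdot,0)$ extends holomorphically to $|\zeta-x|<d$, with the bound $C_\eta\lambda e^{\lambda d}$ for $|\zeta-x|\le d/(1+\eta)$.

We apply this with $x=\re\zeta$ and $d=(1+\eta)|\im\zeta|$, integrate vertically, and use that $g$ is even and $2\ell$-periodic. For small $\alpha>0$, it follows that $g$ extends holomorphically to
\[
D=\{\zeta:|\im\zeta|<\alpha\dist(\re\zeta,\ell\Z)\},\qquad\text{with}\quad|g(\zeta)|\le C\lambda e^{(1+\eta)\lambda|\im\zeta|}.
\]
Let $g_0$ be the sum of the low terms of $g$. By \eqref{modes}, we may decrease $\alpha$ so that $|g_0|\le C$ on $D$.

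Now define
\[
G(\zeta)=\sum_{m\text{ high}}k_m^{-1}a_m(0)e^{ik_m\zeta},\qquad\im\zeta\ge0 .
\]
This function is continuous up to the real axis and is bounded by $C\lambda e^{-(1+3\eta)\lambda\im\zeta}$. On the real axis,
\[
G(\zeta)=2g(\zeta)-2g_0(\zeta)-G(-\zeta),
\]
and the right-hand side is holomorphic in the lower half of $D$. By Morera's theorem, $G$ extends holomorphically to $\Omega=D\cup\{\im\zeta>0\}$. The function $F(\zeta)=e^{-i(1+2\eta)\lambda\zeta}G(\zeta)$ then satisfies
\[
|F(\zeta)|\le C\lambda e^{-\eta\lambda|\im\zeta|}\qquad\text{throughout }\Omega .
\]

Let $h$ be the harmonic measure of the line $\im\zeta=1$ in $\Omega\cap\{\im\zeta<1\}$. By the maximum principle,
\[
\log|F|\le\log(C\lambda)-\eta\lambda h .
\]
The positive function $h$ is $\ell$-periodic. The boundary of $\Omega$ meets the real axis only in $\ell\Z$, and there $\Omega$ has interior angle
\[
\pi/\gamma:=\pi+2\arctan\alpha>\pi .
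\]
Straightening the corner and applying Hopf's lemma gives $h\ge c\re\big((-i\zeta)^\gamma\big)$ near $0$. Hence $h(x+i\rho)\ge c\rho^\gamma$ for all real $x$ and all $\rho\le1/2$.

We conclude that $|G(x+i\rho)|\le C\lambda\exp(-c\rho^\gamma\lambda)$, with $c$ independent of $\rho$. Taking Fourier coefficients in $x$, we get
\[
|a_m(0)|\le C\lambda k_m\exp(k_m\rho-c\rho^\gamma\lambda)\qquad(m\text{ high}).
\]
By \eqref{modes}, the high terms of $u$ sum to at most $C_\rho\lambda\exp((2\rho-c\rho^\gamma)\lambda)$ when $y\le-2\rho$. The low terms are negligible. Since $\gamma<1$, the claim follows for small $\rho$.
\end{proof}

\begin{prop}\label{nbhd}
For some $\rho>0$, the $H^1$ norm of $u$ on $\{z\in M_t:\dist(z,R_t)<3\rho\}$ is negligible.
\end{prop}

\begin{proof}
Let $\rho$ be small and let $d=\rho/10$. Consider a point $z\in\overline{M_t}$ that is within $5\rho$ of the mouth and at distance at least $\rho$ from the two re-entrant corners. The disk $B(z,4d)$ meets at most one side of $M_t$. That side is straight, and we extend $u$ across it by odd reflection. The three ball inequality for the harmonic function $u\cosh(\lambda s)$ gives
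\[
\sup_{B(z,2d)}|u|\le C\lambda e^{4d\lambda}\Big(\sup_{B(z,d)}|u|\Big)^{\sigma_0},
\]
where $\sigma_0\in(0,1)$ is an absolute constant.

Every such point can be reached from $\{y\le-3\rho\}$ by a chain of at most $K$ such points with steps at most $d$, where $K$ is independent of $\rho$. By Proposition \ref{stalk}, at all such points we have
\[
|u|\le C_\rho\lambda^C\exp\big((C\rho-c_1\sigma_0^K\rho^\gamma)\lambda\big),
\]
with $C$ independent of $\rho$. We fix $\rho$ so small that this is negligible. By elliptic estimates, $\nabla u$ is then also negligible on the arcs of radius $2\rho$ about the corners.

Inside one of these arcs, use polar coordinates $(r,\varphi)$ centred at the corner. We have $u=\sum_{k\ge1}b_k(r)\sin(2k\varphi/3)$, where $b_k$ is a multiple of $J_{2k/3}(\lambda r)$. Integrating \eqref{energy} from $0$ gives
\[
2\lambda^2\int_0^{2\rho}|b_k|^2\,r\,dr\le4\rho^2\big(|b_k'(2\rho)|^2+\lambda^2|b_k(2\rho)|^2\big).
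\]
Summing over $k$, we see that $u$ is negligible in $L^2$ inside the arcs. It is thus negligible in $L^2$ on the $5\rho$-neighbourhood of $R_t$, and Caccioppoli's inequality completes the proof.
\end{proof}

Finally, we must exclude concentration on the periodic trajectories in $U_t$ that never enter the stalk. For this we use the inequality of Tur\'an and Nazarov \cite{Na}: if $p$ is a trigonometric polynomial with $k$ nonzero terms and $Y\subset[0,2\pi]$ is measurable, then
\begin{equation}\label{turan}
\sup|p|\le(C/|Y|)^{k-1}\sup_Y|p| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{quant}]
By Proposition \ref{dichotomy}, we may assume \eqref{slow}. Let $\rho$ be as in Proposition \ref{nbhd}. Let $\psi$ be a smooth cutoff that vanishes on the $\rho$-neighbourhood of $R_t$ and equals $1$ outside its $3\rho$-neighbourhood. Then $\psi u$ is in the domain of the Dirichlet Laplacian on $S$, and both $u-\psi u$ and $(\Delta+\lambda^2)\psi u$ are negligible. By the spectral theorem on $S$, for some $c>0$ there is a function
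\[
w=\sum_{|\lambda_{n,k}-\lambda|\le e^{-c\lambda}}c_{n,k}\phi_{n,k}
\]
such that $\|u-w\|$ is negligible. The two-term Weyl law for the disk has remainder $O(\lambda^{2/3})$ \cite{CdV2}, so this sum has $O(\lambda^{2/3})$ terms.

Put $\theta_0=\rho/r_2$. The sector $\{r<r_1+\rho,\ 0<\theta<\theta_0\}$ lies within $3\rho$ of the mouth, so $w$ is negligible on it. For each $r$, we apply \eqref{turan} to $w(r,\cdot)$, taking for $Y$ a half of $(0,\theta_0)$ on which $|w(r,\cdot)|$ is smallest. This gives
\[
\|w(r,\cdot)\|_{L^2(0,\pi)}\le e^{C\lambda^{2/3}}\|w(r,\cdot)\|_{L^2(0,\theta_0)} .
\]
Hence $w$ and $u$ are negligible in $L^2(S\cap\{r<r_1+\rho\})$. This proves the first claim in (b).

For $n<r_1\lambda$ and $r\ge r_1+\rho/4$, the quantity differentiated in \eqref{energy} is comparable to $|f_n'|^2+\lambda^2|f_n|^2$, uniformly in $n$. By Gronwall's inequality, it changes by at most a bounded factor on $[r_1+\rho/4,r_2]$. By Caccioppoli's inequality, $u$ is negligible in $H^1$ on the shell $r_1+\rho/4<r<r_1+\rho/2$. It follows that $\sum_{n<r_1\lambda}f_n\sin n\theta$ is negligible on the whole semi-annulus. The terms of $w$ with $n<r_1\lambda$ therefore have negligible sum, and may be discarded.
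\end{proof}

\section{Main results for the mushroom}\label{results}

We use two known results, both valid for every $t>0$. The first is the local Weyl law \cite[Lemma 4]{ZZ}:
\begin{equation}\label{weyl}
\frac1N\sum_{j\le N}\mu_j(a)\longrightarrow\int a\,d\mu_L .
\end{equation}
The second is Galkowski's theorem \cite{Ga}: there is a set $\mathcal J\subset\N$ of density one such that every semiclassical measure of $(u_j)_{j\in\mathcal J}$ restricts on the open set $U_t$ to a multiple of $\mu_L$.

\begin{proof}[Proof of Theorem \ref{main}]
We begin with (ii). Suppose that a sequence of eigenfunctions converges to a semiclassical measure $\mu$ with $\mu(\I)>0$. Then $\mu$ charges $\{z\in S,\ |z\wedge\xi|>r_1+\epsilon\}$ for some $\epsilon>0$. The operator $\lambda^{-1}D_\theta$ has symbol $z\wedge\xi$, so $\|\Pi_\epsilon u\|$ is bounded below along the sequence. Alternative (b) of Theorem \ref{quant} therefore holds. It shows that $\mu$ has no mass over the stalk, nor on the part of $S^*M_t$ over $S$ where $|z\wedge\xi|<r_1$. That is, $\mu(U_t)=0$.

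For (i), choose symbols $a_i,b_i$ with values in $[0,1]$ whose restrictions to $S^*M_t$ are nonzero, are compactly supported in $\I$ and $U_t$ respectively, and increase to $1_\I$ and $1_{U_t}$. Set
\[
\alpha_j=\sum_i2^{-i}\min(1,|\mu_j(a_i)|),\qquad\beta_j=\sum_i2^{-i}\min(1,|\mu_j(b_i)|).
\]
By (ii), $\min(\alpha_j,\beta_j)\to0$. Let $B=\{j:\beta_j\le\alpha_j\}$ and $A'=\N\setminus B$. Then $\beta_j\to0$ along $B$, so every semiclassical measure of $(u_j)_{j\in B}$ is supported in $\overline\I$. Likewise $\alpha_j\to0$ along $A'$.

When we apply \eqref{weyl} to $a_i$, the indices in $A'$ contribute nothing in the limit. Hence the lower density of $B$ is at least $\int a_i\,d\mu_L$ for every $i$, and so at least $\mu_L(\I)$. In the same way, the lower density of $A'$ is at least $\mu_L(U_t)$. These numbers add up to one, so both are natural densities.

Put $\kappa_j=\re\mu_j(b_1)/\int b_1\,d\mu_{U_t}$. If a subsequence in $\mathcal J$ converges to $\mu$, then $\mu|_{U_t}=(\lim\kappa_j)\,\mu_{U_t}$. As $\mu$ has mass at most one, $\limsup_{\mathcal J}\kappa_j\le1$. On the other hand, $\kappa_j\to0$ along $B$, so \eqref{weyl} shows that the mean of the bounded sequence $(\kappa_j)_{j\in A'}$ tends to $1$. Hence $\kappa_j\to1$ along a subset $A\subset A'\cap\mathcal J$ with the same density as $A'$. Every semiclassical measure of $(u_j)_{j\in A}$ agrees with $\mu_{U_t}$ on $U_t$ and has mass at most one, so it equals $\mu_{U_t}$.
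\end{proof}

\section{Mixed and KAM systems}\label{closed}

In this section $M$ is closed and has dimension $n$. By using a positive quantisation, we may take the $\mu_j$ to be probability measures on $S^*M$. Their weak limits are flow invariant, and \eqref{weyl} holds. We write $N(E)$ for the eigenvalue counting function, and $\pi:S^*M\to M$ for the projection.

\begin{defn}\label{kamdef}
Let $\Gamma\subset\R^n\setminus0$ be an open cone, and let $\Theta\subset\Gamma$ be the cone over a compact set. Let $\chi:\T^n\times\Gamma\to T^*M\setminus0$ be a homogeneous symplectic embedding with
\[
|\xi|_g\circ\chi=K(I)+R(\theta,I),
\]
where $K$ and $R$ are smooth and homogeneous, and $R$ vanishes to infinite order on $\T^n\times\Theta$. Suppose that, for some $\kappa,\tau>0$, we have $|\langle\nabla K(I),k\rangle|\ge\kappa|k|^{-\tau}$ for all $I\in\Theta$ and $k\in\Z^n\setminus0$. The tori $\chi(\T^n\times\{I\})$ with $I\in\Theta$ and $K(I)=1$ are said to form a \emph{KAM family}.
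\end{defn}

This is the Birkhoff normal form that KAM theory provides for metrics close to a nondegenerate integrable one \cite{CdV1,Ps,La}. The associated quasimodes are due to Colin de Verdi\`ere \cite{CdV1}; see also \cite{La,Po} and \cite[Chapter 5]{G1}.

\begin{prop}\label{cdv}
Let $\K$ be a KAM set, and let $H=-\Delta+Q$ with $Q$ a self-adjoint classical pseudodifferential operator of order zero. There are unit vectors $v_i$, real numbers $E_i'\to\infty$ and tori $\Lambda_i\subset\K$ such that
\begin{enumerate}
\item $\|(H-E_i')v_i\|=O(E_i'^{-\infty})$, and $\langle v_i,v_l\rangle=O((E_i'+E_l')^{-\infty})$ for $i\ne l$;
\item $\langle Pv_i,v_i\rangle-\int\sigma(P)\,d\nu_{\Lambda_i}\to0$ for every classical operator $P$ of order zero;
\item every torus in $\K$ is a limit of a subsequence of $(\Lambda_i)$, and $N(E)^{-1}\sum_{E_i'\le E}\nu_{\Lambda_i}\to\mu_L|_\K$.
\end{enumerate}
\end{prop}

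We recall the construction, since we need it with the lower order term $Q$. Disjoint families give microlocally disjoint quasimodes, so it is enough to treat one family. A microlocally unitary quantisation of $\chi$ conjugates $H$ to an operator on the Maslov line bundle over $\T^n$, with principal symbol $(K+R)^2$. A further conjugation by $e^{iP}$, with $P$ of order $-l$, changes the term of order $1-l$ by $\pm2K\langle\nabla K,\partial_\theta\sigma(P)\rangle$, modulo functions flat on $\Theta$. The Diophantine condition allows us to remove the $\theta$-dependence of each term in turn, modulo flat functions. The resulting symbol is $K^0(I)+R^0(\theta,I)$, with every term of $R^0$ flat on $\Theta$.

The $v_i$ are the normalised images of the exponentials $e^{i\langle m,\theta\rangle}$, where $m$ is large, lies in the lattice $\Z^n$ shifted by the Maslov class, and satisfies $\dist(m,\Theta)\le\sqrt n$. We take $E_i'=K^0(m)$, and $\Lambda_i$ is the torus on a ray of $\Theta$ nearest to $m$. Since $\Theta$ is closed, (3) is a lattice point count.

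Choose $\delta_i=O(E_i'^{-\infty})$ with $0<\delta_i<1$ and $\|(H-E_i')v_i\|\le\delta_i^2$ for large $i$. We write $i\sim j$ if $|E_j-E_i'|\le\delta_i$. By Proposition \ref{cdv}(1),
\[
\sum_{j\sim i}|\langle v_i,u_j\rangle|^2=1-o(1),\qquad\sum_{i\sim j}|\langle v_i,u_j\rangle|^2\le1+o(1).
\]
Suppose that $f_i,g_j\ge0$ are bounded and that $f_i\le g_j+o(1)$ for $i\sim j$. Multiplying by $|\langle v_i,u_j\rangle|^2$, summing, and using Weyl's law, we obtain
\begin{equation}\label{count}
\sum_{E_i'\le E}f_i\le\sum_{E_j\le E}g_j+o(N(E)).
\end{equation}
When we apply Theorem \ref{speed} below, we add a constant to the operator so that \eqref{hyp} holds with $a=2/n$.

\subsection{Mixed systems}

\begin{proof}[Proof of Theorem \ref{mixed}]
We use the same letter for $V$ and its principal symbol. Subtracting a constant, we may assume that $\int V\,d\mu_U=0$. The time average $\bar V$ then vanishes almost everywhere on $U$, and is nonzero almost everywhere on $\I$.

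Let $t$ be outside the exceptional set of Theorem \ref{speed} for the family $-\Delta+tV$, and put $s_j=\langle Vu_j,u_j\rangle$. For any KAM set $\K\subset\I$, Theorem \ref{speed} and Proposition \ref{cdv} show that
\begin{equation}\label{match}
s_j-\bar V(\Lambda_i)\to0\qquad\text{for }i\sim j .
\end{equation}
By a \emph{mean} of a set $Z\subset\N$ we understand a weak limit point of $N^{-1}\sum_{j\le N,\,j\in Z}\mu_j$. Every mean is invariant and is bounded above by $\mu_L$.

Take $\epsilon>0$ with $\mu_L(|\bar V|=\epsilon)=0$, and let $\tau$ be a mean of $\{j:s_j>\epsilon\}$. By \eqref{match}, we may apply \eqref{count} with $f_i=(\bar V(\Lambda_i)-\epsilon)_+$ and $g_j=(s_j-\epsilon)_+$. Letting $\K$ exhaust $\I$, we get
\[
\int(\bar V-\epsilon)_+\,d\mu_L\le\int(V-\epsilon)\,d\tau=\int(\bar V-\epsilon)\,d\tau .
\]
Since $0\le\tau\le\mu_L$, this forces $\tau=\mu_L|_{\{\bar V>\epsilon\}}$. The same argument applies to $-V$. Hence $\{j:|s_j|>\epsilon\}$ has the unique mean $\mu_L|_{\{|\bar V|>\epsilon\}}$.

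If $\epsilon_j$ decreases to zero slowly enough, it follows that $B'=\{j:|s_j|>\epsilon_j\}$ has the unique mean $\mu_L|_\I$. Its complement $A'$ then has the unique mean $\mu_L|_U$. In particular, these sets have the required natural densities.

The nonnegative numbers $\mu_j(\dist(\cdot,\I))$ have average zero over $B'$. They therefore tend to zero along a subset $B\subset B'$ of the same density, and $B$ has property (3) of Conjecture \ref{con}.

For $A'$ we use Zelditch's convexity argument \cite{Ze}. Let $a$ be real and continuous, let $\epsilon>0$, and put
\[
Z=\Big\{j\in A':\mu_j(a)>\int a\,d\mu_U+\epsilon\Big\}.
\]
Any mean of $Z$ is invariant and bounded by $\mu_L|_U$, so by ergodicity it is a multiple of $\mu_U$. By the definition of $Z$, that multiple is zero. Thus $Z$ has density zero. A diagonal argument over a countable dense set of functions $a$ gives $A\subset A'$, of the same density, along which $\mu_j\to\mu_U$.
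\end{proof}

\begin{remark}\label{generic}
Suppose that $M$ is not covered by a torus. Then $\pi|_\Lambda$ has a critical point for every $\Lambda$, so $\pi_*\nu_\Lambda$ does not have a bounded density. The measure $\pi_*\mu_U$ does, so the two measures differ. Let $V=\sum\omega_kV_k$, where the $V_k$ are summable in $C^\infty(M)$ and span a dense subspace of $C(M)$. For each $\Lambda$, the difference of the two sides of \eqref{speeds} is a nonzero linear function of $\omega$. By Fubini's theorem, \eqref{speeds} holds for almost every $\omega$. Since $\nu_\Lambda\ne\mu_U$, the same argument applies to $\sum\omega_kQ_k$ on any closed manifold.
\end{remark}

\subsection{KAM systems}

Variations of the metric detect only the second moments of a measure. These are enough to identify a torus.

\begin{lem}\label{moments}
Let $\Lambda$ belong to a KAM family. Let $\mu$ be an invariant probability measure on $S^*M$ with $\int\gamma\,d\mu=\int\gamma\,d\nu_\Lambda$ for every continuous quadratic form $\gamma$. If $\Lambda$ is a graph, or if $M$ is an orientable surface, then $\mu$ is a convex combination of $\nu_\Lambda$ and $\nu_{-\Lambda}$.
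\end{lem}

\begin{proof}
The flows on $\pm\Lambda$ are uniquely ergodic. It therefore suffices to show that the restriction $\mu'$ of $\mu$ to the complement of $\Lambda\cup-\Lambda$ vanishes. If $\Lambda=\{\xi=p(x)\}$ is a graph, this follows by taking $\gamma=|\xi|^2-\langle\xi,p(x)\rangle^2$.

Now let $M$ be an orientable surface, and suppose first that $\pi|_\Lambda$ has no critical points. Then it is a covering map, $M$ is a torus, and the deck transformations $T$ are translations. The tautological one-form $\alpha$ is closed on $\Lambda$, so $T^*\alpha-\alpha$ is exact and vanishes at some point $z$. This says that $Tz=z$. Hence $T$ is the identity and $\Lambda$ is a graph.

Suppose instead that the critical set $\Sigma$ is nonempty. Along each trajectory it is the zero set of a nontrivial normal Jacobi field. Such zeros are simple, so $\Sigma$ is a compact curve transverse to the flow. There are two cases.
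\begin{itemize}
\item Some component of $\Sigma$ projects to a point $x_0$. That component is then the whole fibre $S^*_{x_0}M$, so every geodesic through $x_0$ lies in $\Lambda$. We put $C=\{x_0\}$ and $p=1$.
\item Some closed arc of $\Sigma$ is embedded by $\pi$ as an arc $C$. The geodesics tangent to $C$ then lie in $\pm\Lambda$, and transversality says that $C$ has nowhere vanishing geodesic curvature. We put $p=1/2$.
\end{itemize}
Let $T_\epsilon(z)$ be the time that the unit geodesic segment starting at $z$ spends in the $\epsilon$-neighbourhood $C_\epsilon$ of $C$. In both cases $\epsilon^{-p}T_\epsilon$ is uniformly bounded, tends to zero pointwise off $\pm\Lambda$, and is bounded below on a nonempty open subset of $\Lambda$. For any invariant measure $m$ we have $\pi_*m(C_\epsilon)=\int T_\epsilon\,dm$. Consequently
\[
\pi_*\mu'(C_\epsilon)=o(\epsilon^p),\qquad\pi_*\nu_\Lambda(C_\epsilon)\ge c\epsilon^p .
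\]
Taking $\gamma=f(x)|\xi|^2$ shows that $\pi_*\mu=\pi_*\nu_\Lambda=\pi_*\nu_{-\Lambda}$. Thus $\pi_*\mu'=\mu'(S^*M)\,\pi_*\nu_\Lambda$, and we conclude that $\mu'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kam}]
In case (i), we identify the spaces $L^2(M,g_\omega)$ by means of half-densities. In both cases we may then apply Theorem \ref{speed} in a single variable $\omega_k$, with the others fixed. The condition defining $X$ in Section \ref{flow} is closed, jointly in all the parameters, on the open set where the relevant eigenvalues are distinct. The exceptional sets are therefore Borel in $\omega$. By Fubini's theorem, for almost every $\omega$ the conclusion of Theorem \ref{speed} holds in every variable $\omega_k$.

Fix such an $\omega$, and then any admissible KAM set $\K$. Let
\[
B=\{j:i\sim j\text{ for some }i\}.
\]
Suppose that $\mu_j\to\mu$ along a subsequence in $B$. Passing to a further subsequence, we may assume that the associated tori $\Lambda_i$ converge to some $\Lambda\subset\K$. For each $k$, the speeds of $u_j$ and $v_i$ in the variable $\omega_k$ differ by $o(1)$.

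In case (ii), this gives $\int\sigma(Q_k)\,d\mu=\int\sigma(Q_k)\,d\nu_\Lambda$ for all $k$, and so $\mu=\nu_\Lambda$. In case (i), the derivative of the Laplacian in $\omega_k$ is a second order operator with principal symbol $\gamma_k$. Dividing by $E_j$, we get $\int\gamma_k\,d\mu=\int\gamma_k\,d\nu_\Lambda$ for all $k$, so Lemma \ref{moments} applies. Since the $u_j$ are real, $\mu$ is invariant under $\xi\mapsto-\xi$, and hence $\mu=\frac12(\nu_\Lambda+\nu_{-\Lambda})$.

Each large $i$ is related to some $j$, so by Proposition \ref{cdv}(3) every torus in $\K$ occurs in this way. By \eqref{count} with $f_i=1$ and $g_j=1_B(j)$, the lower density of $B$ is at least $\mu_L(\K)$. Finally, all semiclassical measures along $B$ are supported in the compact set $\K$. Applying \eqref{weyl} to symbols decreasing to $1_\K$ shows that the upper density of $B$ is at most $\mu_L(\K)$.
\end{proof}

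\begin{thebibliography}{99}
\bibitem{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, with an appendix by the author and L. Hillairet, Ann. of Math. 171 (2010), 605--618.
\end{thebibliography}

\end{document}
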